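\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[breaklinks]{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Ob}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\rf}{\mathfrak{r}}
\newcommand{\tf}{\mathfrak{t}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Class numbers of real quadratic fields]
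{Class numbers of real quadratic fields: exact divisibility by $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that infinitely many real quadratic fields have class number divisible by $3$ but not by $9$. The sum of $D^{-1/3}$ over their discriminants diverges, and the prime $3$ may be required to split or to be inert.

The Cohen--Lenstra heuristics predict that, for an odd prime $p$, every finite abelian $p$-group is the $p$-class group of infinitely many real quadratic fields. To our knowledge, $\ZZ/3\ZZ$ is the first nontrivial group for which this is proved. We sum Cohen's Eisenstein coefficients of weight $13/2$ over discriminants of cubic trinomials and determine the sum modulo $9$ by means of Hecke operators.

As an application, we obtain infinitely many real quadratic fields that satisfy Greenberg's conjecture at $3$ with a nontrivial Iwasawa module.
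\end{abstract}
\maketitle

\section{Introduction}

Gauss observed that real quadratic fields often have very small class number, and it is still unknown whether infinitely many of them have class number one. A more accessible question concerns one prime at a time. Let $D>1$ be a fundamental discriminant, let $h(D)$ be the class number of $\QQ(\sqrt D)$, and let $p$ be an odd prime. According to Cohen and Lenstra~\cite{CohenLenstra}, a finite abelian $p$-group $G$ should be the $p$-class group of $\QQ(\sqrt D)$ for a proportion
\[
\frac{1}{|G|\,|\operatorname{Aut}G|}\prod_{i=2}^{\infty}(1-p^{-i})
\]
of all $D$. For $G=\ZZ/3\ZZ$ this is about $14\%$. See \cite{Ellenberg} for a recent survey. A first test of the prediction is to show that a given group $G$ occurs infinitely often.

This is known for the trivial group. Davenport and Heilbronn~\cite{DH} showed that $3\nmid h(D)$ for at least $5/6$ of all $D$. For $p>3$, Ono~\cite{Ono} and Byeon~\cite{Byeon} proved that
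\[
\#\{D\le X:\ p\nmid h(D)\}\gg_p\frac{\sqrt X}{\log X}.
\]
They use Cohen's Eisenstein series and the $p$-adic class number formula, along the lines of the work of Kohnen and Ono~\cite{KohnenOno} on imaginary quadratic fields. The deduction of indivisibility from a finite sum of class numbers goes back to Hartung~\cite{Hartung}. For CM extensions of totally real fields, Ho\`ang~\cite{Hoang} gave a version that keeps track of valuations. There a nonzero sum of Eisenstein coefficients, called a witness, bounds the $p$-adic valuation of the relative class numbers produced, even when $p$ divides the sum. We use this form of the argument, and the word, in \S\ref{ss:witness}.

In the opposite direction, Honda~\cite{Honda} used cubic trinomials to construct infinitely many $D$ with $3\mid h(D)$. Yamamoto~\cite{Yamamoto} and Weinberger~\cite{Weinberger} replaced $3$ by an arbitrary integer. The number of $D\le X$ with $3\mid h(D)$ is $\gg X^{5/6}$ by Chakraborty and Murty~\cite{CM}, and $\gg_\epsilon X^{9/10-\epsilon}$ by Heath-Brown~\cite{HB}.

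The results of the first kind bound the $p$-class group from above, and those of the second kind bound it from below, but they concern different fields. As far as we know, no nontrivial $p$-group with $p$ odd has been shown to occur for infinitely many real quadratic fields. We obtain both bounds for the same fields and settle the case $G=\ZZ/3\ZZ$.

\medskip
\noindent\textbf{Main result.}

Write $A(K)$ for the Sylow $3$-subgroup of the class group of a number field $K$.

\begin{maintheorem}
There are infinitely many real quadratic fields $K$ with $A(K)\cong\ZZ/3\ZZ$. More precisely, for $a=13$ and for $a=17$,
\[
\sum_{\substack{D\equiv a\ (\mathrm{mod}\ 24)\\ 3\mid h(D),\ 9\nmid h(D)}}D^{-1/3}=\infty,
\]
where $D$ runs over positive fundamental discriminants. In particular, for each $\epsilon>0$ there are arbitrarily large $X$ such that
\[
\#\{D\le X:\ D\equiv a\ (\mathrm{mod}\ 24),\ 3\mid h(D),\ 9\nmid h(D)\}
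>\frac{X^{1/3}}{(\log X)^{1+\epsilon}}.
\]
\end{maintheorem}

The prime $3$ splits when $a=13$ and is inert when $a=17$.

The fields are found among those of the form $\QQ(\sqrt{4P^3-27Q^2})$. Under simple conditions on $P$ and $Q$, the trinomial $x^3-Px+Q$ gives an unramified cubic extension, so that $3$ divides the class number. For fixed $P$ only finitely many $Q$ give a real field. We add up the corresponding coefficients of Cohen's Eisenstein series of weight $13/2$ and call the result $w(P)$. If $9\nmid w(P)$, then one of these fields has class number not divisible by $9$.

The sum $w(P)$ is a Fourier coefficient of a modular form of weight $7$. Since this weight is integral, Galois representations are available. They give
\[
w(P\ell)\equiv2w(P)\pmod 9
\]
for all large primes $\ell$ that split completely in a certain number field. Thus one value of $P$ with $9\nmid w(P)$ gives many others. The initial values are $P=4$ and $P=5$. They involve only $\QQ(\sqrt{229})$ and $\QQ(\sqrt{473})$, and are checked by hand.

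It remains to see that new fields appear. If $\QQ(\sqrt D)$ contributes to $w(P\ell)$, then $\ell$ splits in $\QQ(\sqrt{-3D})$, and a prime above $\ell$ lies in one of a few ideal classes. We can therefore remove any given field by a suitable choice of $\ell$, and a field of large discriminant accounts for few primes $\ell$. This yields the divergence in the Main Theorem.

Let $K_n$ be the $n$th layer of the cyclotomic $\ZZ_3$-extension of a real quadratic field $K$. Iwasawa proved that $|A(K_n)|=3^{\lambda n+\mu3^n+\nu}$ for large $n$, and Greenberg~\cite{Greenberg} conjectured that $\lambda=\mu=0$. The conjecture has been verified for $D<100{,}000$ in \cite{MPS}. It also holds for the infinite families of Nakagawa--Horie~\cite{NH} and Taya~\cite{Taya}, in which every $A(K_n)$ is trivial. Our fields give an infinite family in which these groups are nontrivial.

\begin{theorem}\label{thm:iwasawa}
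There are infinitely many real quadratic fields $K$ in which $3$ splits and
\[
A(K_n)\cong\ZZ/3\ZZ\qquad\text{for every }n\ge0.
\]
For these fields $(\lambda,\mu,\nu)=(0,0,1)$. The sum of $D^{-1/3}$ over their discriminants diverges.
\end{theorem}

The method depends on the fact that $4P^3-27Q^2$ is quadratic in $Q$ with negative leading coefficient. We obtain no result for groups other than $\ZZ/3\ZZ$. The lower bound is proved along a sequence of $X$, and it is far below the predicted positive proportion.

Section~\ref{sec:prelim} recalls Cohen's series and the cubic extensions. Section~\ref{sec:hecke} defines $w(P)$ and proves the congruence for $w(P\ell)$. Section~\ref{sec:reflected} studies the auxiliary primes in $\QQ(\sqrt{-3D})$. The Main Theorem is proved in Section~\ref{sec:main}, and Theorem~\ref{thm:iwasawa} in Section~\ref{sec:iwasawa}.

\section{Preliminaries}\label{sec:prelim}

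\subsection{Notation}
The letter $D$ always denotes a fundamental discriminant greater than $1$. We write $\chi_D$ for its quadratic character and $\varepsilon_D$ for the fundamental unit of $\QQ(\sqrt D)$.

Fix an embedding $\overline\QQ\hookrightarrow\overline\QQ_3$. Let $v$ be the valuation with $v(3)=1$, and let $\log_3$ be the $3$-adic logarithm. Congruences between rational numbers modulo $9$ are understood in $\QQ_3$. If $3\nmid D$, then a power of $\varepsilon_D$ with exponent prime to $3$ is congruent to $1$ modulo $3$. Since $v(\log_3u)=v(u-1)$ whenever $v(u-1)\ge1$, we have
\begin{equation}\label{eq:log}
v(\log_3\varepsilon_D)\ge1.
\end{equation}

For $z$ in the upper half-plane put $q=e^{2\pi iz}$ and $\theta(z)=\sum_{n\in\ZZ}q^{n^2}$.

\subsection{Cohen's Eisenstein series}
By \cite[Theorem~3.1]{Cohen}, there is a holomorphic modular form
\[
\HH(z)=\sum_{N\ge0}c(N)q^N
\]
of weight $13/2$ on $\Gamma_0(4)$, with rational coefficients, such that
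\begin{equation}\label{eq:cohen}
c(Dy^2)=L(-5,\chi_D)\sum_{d\mid y}\mu(d)\chi_D(d)\,d^5\sigma_{11}(y/d)
\qquad(y\ge1).
\end{equation}
Here $\mu$ is the M\"obius function and $\sigma_{11}(m)=\sum_{d\mid m}d^{11}$. In Cohen's notation, $c(N)=H(6,N)$. We put $c(N)=0$ for $N<0$.

The divisor sum in \eqref{eq:cohen} is an integer and is multiplicative in $y$. Hence, for $N=Dy^2$ and a prime $\ell\nmid N$,
\begin{equation}\label{eq:square}
c(\ell^2N)=\bigl(1+\ell^{11}-\chi_D(\ell)\ell^5\bigr)c(N).
\end{equation}

The weight $13/2$ is chosen so that the next lemma holds modulo $9$.

\begin{lemma}\label{lem:valuation}
Suppose that $3\nmid D$, and put
\[
e(D)=v(h(D))+v(\log_3\varepsilon_D)-1.
\]
Then $\min\{v(c(D)),2\}=\min\{e(D),2\}$, and $v(c(Dy^2))\ge v(c(D))\ge0$ for every $y\ge1$.
\end{lemma}

\begin{proof}
Let $L_3(s,\chi_D)$ be the Kubota--Leopoldt function. The Teichm\"uller character at $3$ has order $2$, so the interpolation formula \cite[Theorem~5.11]{Washington} gives
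\[
L_3(-5,\chi_D)=\bigl(1-\chi_D(3)3^5\bigr)c(D).
\]
By \cite[Theorem~5.12]{Washington}, we have $L_3(s,\chi_D)=\sum_{i\ge0}\alpha_i(s-1)^i$ with $v(\alpha_0)\ge0$ and $v(\alpha_i)\ge1$ for $i\ge1$. Taking $s-1=-6$, we obtain
\[
L_3(-5,\chi_D)\equiv L_3(1,\chi_D)\pmod9.
\]
The $3$-adic class number formula \cite[Theorem~5.24]{Washington} reads
\[
L_3(1,\chi_D)=\pm\Bigl(1-\frac{\chi_D(3)}{3}\Bigr)
\frac{2h(D)\log_3\varepsilon_D}{\sqrt D},
\]
and the right-hand side has valuation $e(D)$. This proves the first assertion. The second follows from \eqref{eq:log} and \eqref{eq:cohen}.
\end{proof}

\subsection{Unramified cubic extensions}

\begin{definition}
A positive integer $P$ is \emph{admissible} if $P\equiv4$ or $5\pmod6$. Its \emph{type} is $a=13$ in the first case and $a=17$ in the second. We say that $D$ \emph{belongs to} an admissible integer $P$ if
\begin{equation}\label{eq:belongs}
4P^3-27Q^2=Dy^2
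\end{equation}
for some integers $y\ge1$ and $Q$ with $\gcd(Q,6P)=1$.
\end{definition}

If $P$ has type $a$ and $Q$ is odd, then
\begin{equation}\label{eq:mod24}
4P^3-27Q^2\equiv a\pmod{24}.
\end{equation}
A positive integer congruent to $13$ or $17$ modulo $24$ is not a square. It can be written uniquely as $Dy^2$ with $y\ge1$, and then $\gcd(y,6)=1$ and $D$ lies in the same class modulo $24$.

The following construction is a case of that of Honda~\cite{Honda}.

\begin{lemma}\label{lem:cubic}
Let $D$ belong to an admissible integer $P$. Then $K=\QQ(\sqrt D)$ has an unramified cyclic cubic extension $H$, and so $3\mid h(D)$. If $P$ has type $13$, then $H$ can be chosen so that both primes of $K$ above $3$ are inert in $H$.
\end{lemma}

\begin{proof}
Take $Q$ as in \eqref{eq:belongs} and put $f=x^3-Px+Q$. In type $13$ we have $f\equiv x^3-x\pm1\pmod3$, and in type $17$ we have $f\equiv x^3+x+1\pmod2$. Thus $f$ is irreducible. Its discriminant is $Dy^2$, so its splitting field $H$ is cyclic of degree $3$ over $K$.

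Suppose that a prime ideal $\rf$ of $H$ ramifies over $K$. Its inertia group permutes the roots of $f$ transitively, so the three roots are congruent modulo $\rf$. Hence $\rf\mid Dy^2$, and in particular $\rf\nmid3$. The roots have sum zero, so each of them lies in $\rf$. Then $\rf$ divides both $P$ and $Q$, which is impossible. No infinite prime ramifies in a cyclic extension of odd degree.

In type $13$, the Frobenius at $3$ in $\Gal(H/\QQ)$ is a $3$-cycle. This gives the last assertion.
\end{proof}

\section{Witness sums and Hecke operators}\label{sec:hecke}

\subsection{The witness sum}\label{ss:witness}
For an admissible integer $P$ put
\begin{equation}\label{eq:w}
w(P)=\sum_{\substack{Q\in\ZZ\\ \gcd(Q,6P)=1}}c(4P^3-27Q^2).
\end{equation}
The sum is finite. Its terms are $3$-integral by \eqref{eq:mod24} and Lemma~\ref{lem:valuation}.

\begin{definition}
An admissible integer $P$ is a \emph{witness} if $w(P)\not\equiv0\pmod9$. For $a\in\{13,17\}$, let $\DD_a$ be the set of $D$ that belong to some admissible integer of type $a$ and satisfy
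\[
v(h(D))=v(\log_3\varepsilon_D)=1.
\]
\end{definition}

\begin{proposition}\label{prop:field}
If $P$ is a witness of type $a$, then some $D\in\DD_a$ belongs to $P$.
\end{proposition}

\begin{proof}
Some term $c(Dy^2)$ of \eqref{eq:w} has valuation at most $1$. Lemma~\ref{lem:valuation} gives $e(D)\le1$, that is,
\[
v(h(D))+v(\log_3\varepsilon_D)\le2.
\]
Each summand on the left is at least $1$, by Lemma~\ref{lem:cubic} and \eqref{eq:log}.
\end{proof}

\subsection{A modular form of weight \texorpdfstring{$7$}{7}}
Fix an admissible integer $P$, and put
\[
G_P(z)=\HH(z)\sum_{d\mid6P}\mu(d)\,\theta(27d^2z)=\sum_{n\ge0}b(n)q^n.
\]
This is a holomorphic modular form of weight $7$ on $\Gamma_1(M)$, where $M=108(6P)^2$. The sum over $d$ equals $\sum_{\gcd(Q,6P)=1}q^{27Q^2}$. Therefore
\begin{equation}\label{eq:b}
b(n)=\sum_{\gcd(Q,6P)=1}c(n-27Q^2),
\qquad b(4P^3)=w(P).
\end{equation}

The argument for the next lemma is due to Serre~\cite{Serre}. We give it because we need to know where the field $L_P$ ramifies.

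\begin{lemma}\label{lem:hecke}
There is a finite Galois extension $L_P/\QQ$, containing $\QQ(\zeta_{72})$ and unramified at all primes not dividing $6P$, such that
\[
b(4P^3\ell^j)\equiv(j+1)\,b(4P^3)\pmod9\qquad(j\ge0)
\]
for every prime $\ell\nmid6P$ that splits completely in $L_P$.
\end{lemma}

\begin{proof}
Put $n=4P^3$. The space $M_7(\Gamma_1(M))$ has a basis of forms with algebraic coefficients that are eigenforms for the diamond operators and for all $T_\ell$ with $\ell\nmid M$. Since $G_P$ has rational coefficients, it is a finite sum of such eigenforms $g_i=\sum_m b_i(m)q^m$. Let $\psi_i$ be the character of $g_i$, and let $t_i(\ell)$ be its $T_\ell$-eigenvalue.

Let $\Ob$ be the ring of integers of a sufficiently large finite extension of $\QQ_3$. There are continuous representations
\[
\rho_i:\Gal(\overline\QQ/\QQ)\longrightarrow\GL_2(\Ob),
\]
unramified at every $\ell\nmid6P$, such that the Frobenius at $\ell$ has trace $t_i(\ell)$ and determinant $\psi_i(\ell)\ell^6$. For cusp forms this is Deligne's theorem~\cite{Deligne}; see also \cite[Th\'eor\`eme~6.1]{DS}. For Eisenstein series, $\rho_i$ is a sum of two characters.

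Choose $s\ge1$ such that $3^sb_i(n)\in9\Ob$ for all $i$. Let $L_P$ be the compositum of $\QQ(\zeta_{72})$ and the fields cut out by the representations $\rho_i$ modulo $3^s$. If $\ell\nmid6P$ splits completely in $L_P$, then
\[
t_i(\ell)\equiv2,\qquad\psi_i(\ell)\ell^6\equiv1\pmod{3^s}.
\]
Since $\ell\nmid n$, the Hecke relations give $b_i(n\ell^j)=u_jb_i(n)$, where
\[
u_0=1,\qquad u_1=t_i(\ell),\qquad
u_{j+1}=t_i(\ell)u_j-\psi_i(\ell)\ell^6u_{j-1}.
\]
By induction, $u_j\equiv j+1\pmod{3^s}$. Summing over $i$ proves the lemma.
\end{proof}

\subsection{Production of new witnesses}
For each admissible $P$ fix a field $L_P$ as in Lemma~\ref{lem:hecke}. Let $\PP_P$ be the set of primes $\ell>P^3$ that split completely in $L_P$. By Chebotarev's theorem, $\PP_P$ has density $1/[L_P:\QQ]$.

\begin{proposition}\label{prop:production}
Let $P$ be admissible and let $\ell\in\PP_P$. Then $P\ell$ is admissible of the same type as $P$, and
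\[
w(P\ell)\equiv2w(P)\pmod9.
\]
In particular, if $P$ is a witness, then so is $P\ell$.
\end{proposition}

\begin{proof}
We have $\ell\equiv1\pmod{72}$, which gives the first assertion. Put $n=4P^3$. In the expression \eqref{eq:b} for $b(n\ell^3)$, the terms with $\ell\nmid Q$ add up to $w(P\ell)$. Writing $Q=\ell R$ in the remaining terms, we obtain
\begin{equation}\label{eq:split}
b(n\ell^3)=w(P\ell)+\sum_{\gcd(R,6P)=1}c\bigl(\ell^2(n\ell-27R^2)\bigr).
\end{equation}

Consider an index $R$ for which $N=n\ell-27R^2\ge0$. By \eqref{eq:mod24} and $\ell\equiv1\pmod{24}$, we can write $N=Dy^2$ with $3\nmid D$. We have $R\ne0$ and $27R^2\le n\ell<4\ell^2$, so $\ell\nmid R$. Thus $N\equiv-27R^2\pmod\ell$ is a nonzero square modulo $\ell$, because $\ell\equiv1\pmod3$. Hence $\chi_D(\ell)=1$. Since $c(N)$ is $3$-integral and $\ell\equiv1\pmod9$, equation \eqref{eq:square} gives
\[
c(\ell^2N)=(1+\ell^{11}-\ell^5)c(N)\equiv c(N)\pmod9.
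\]
The sum in \eqref{eq:split} is therefore congruent to $b(n\ell)$. By Lemma~\ref{lem:hecke},
\[
w(P\ell)\equiv b(n\ell^3)-b(n\ell)\equiv4b(n)-2b(n)=2w(P)\pmod9.\qedhere
\]
\end{proof}

\section{The reflected field}\label{sec:reflected}

Throughout this section, $D\in\DD_{13}\cup\DD_{17}$. The field $K^*=\QQ(\sqrt{-3D})$ has discriminant $-3D$. Let $h^*_D$ be its class number. Siegel's theorem gives
\begin{equation}\label{eq:siegel}
h_D^*\gg D^{4/9}.
\end{equation}
By Scholz's reflection theorem \cite[Theorem~10.10]{Washington}, the $3$-rank of $\Cl(K^*)$ exceeds that of $\Cl(\QQ(\sqrt D))$ by at most one. Since $v(h(D))=1$, it follows that
\begin{equation}\label{eq:scholz}
\#\Cl(K^*)[3]\le9.
\end{equation}

\subsection{The ideal class of an auxiliary prime}
For a positive integer $P$, let $r_D(P)$ be the number of integral ideals of $K^*$ of norm $P$ that are coprime to their conjugates. If $\omega(P)$ is the number of primes dividing $P$, then
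\begin{equation}\label{eq:r}
r_D(P)=
\begin{cases}
2^{\omega(P)},&\text{if every prime dividing $P$ splits in $K^*$},\\
0,&\text{otherwise}.
\end{cases}
\end{equation}
In particular, $r_D(P)\ne0$ implies $\gcd(D,6P)=1$. For $C\in\Cl(K^*)$, let $S(D,C)$ be the set of rational primes that are norms of integral ideals in $C$.

\begin{lemma}\label{lem:classes}
Let $P$ be admissible. There is a set $\mathcal C_D(P)\subseteq\Cl(K^*)$ with at most $9r_D(P)$ elements and with the following property. If $\ell\in\PP_P$ and $D$ belongs to $P\ell$, then
\[
\ell\ge\frac{D^{1/3}}{2P}
\qquad\text{and}\qquad
\ell\in S(D,C)\ \text{ for some }C\in\mathcal C_D(P).
\]
\end{lemma}

\begin{proof}
Let $\tf$ be the prime of $K^*$ above $3$. Let $\mathcal C_D(P)$ consist of the classes $C$ such that $C^3[\fb]^3[\tf]=1$ for one of the ideals $\fb$ counted by $r_D(P)$. The bound on its size follows from \eqref{eq:scholz}.

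Suppose that $4(P\ell)^3-27Q^2=Dy^2$ with $\gcd(Q,6P\ell)=1$. Then $D\le4(P\ell)^3$, which gives the inequality. The element
\[
\pi=\frac{9Q+y\sqrt{-3D}}{2}
\]
has trace $9Q$ and norm $3(P\ell)^3$, so it is an algebraic integer. Its trace is prime to $P\ell$. Hence no prime ideal dividing $P\ell$ divides both $\pi$ and $\bar\pi$. It follows that
\[
(\pi)=\tf\,\fa^3,
\]
where $\fa$ has norm $P\ell$ and is coprime to $\bar\fa$. Since $\ell\nmid P$, we can write $\fa=\fb\lf$ with $\fb$ of norm $P$ and $\lf$ of norm $\ell$. Then $[\lf]\in\mathcal C_D(P)$.
\end{proof}

\subsection{Primes in an ideal class}
The first estimate below is for fixed $D$, and its constants do not depend on $P$. The second is uniform in $D$.

\begin{lemma}\label{lem:density}
Let $P$ be admissible, and suppose that $\gcd(D,6P)=1$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item The primes that split in $K^*$ have relative density $1/2$ in $\PP_P$.
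\item For each $C\in\Cl(K^*)$, the set $S(D,C)\cap\PP_P$ has relative density at most $2/h_D^*$ in $\PP_P$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A prime dividing $D$ ramifies in $K^*$ and not in $L_P$. Thus $K^*\not\subseteq L_P$, and Chebotarev's theorem gives the assertion.

(b) The Hilbert class field $H^*$ of $K^*$ is Galois over $\QQ$ of degree $2h_D^*$. Put $E=H^*\cap L_P$ and $m=[E:\QQ]$. A prime that ramifies in $E$ divides both $3D$ and $6P$, so it equals $3$. Its ramification index is at most $2$. The discriminant of $E$ therefore has absolute value at most $3^{m/2}$. By Minkowski's bound, this absolute value is at least $(\pi/3)(3\pi/4)^{m-1}$ when $m\ge2$. The latter number exceeds $3^{m/2}$ for $m\ge3$, so $m\le2$.

If $\ell\in S(D,C)$ and $\ell\nmid3D$, then the Frobenius class of $\ell$ in $\Gal(H^*/\QQ)$ consists of the Artin symbols of $C$ and $C^{-1}$. At most two elements of $\Gal(H^*L_P/\QQ)$ restrict to one of these and are trivial on $L_P$. Hence $S(D,C)\cap\PP_P$ has density at most
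\[
\frac{2}{[H^*L_P:\QQ]}=\frac{m}{h_D^*\,[L_P:\QQ]}
\le\frac{2}{h_D^*}\cdot\frac1{[L_P:\QQ]}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:uniform}
For $C\in\Cl(K^*)$, $Y>0$ and $Z\ge16$, we have
\[
\sum_{\substack{\ell\in S(D,C)\\ Y\le\ell\le Z}}\frac1\ell
\ll\frac1Y+D^{-1/3}\log\log Z,
\]
with an absolute implied constant.
\end{lemma}

\begin{proof}
The elements of $S(D,C)$ are the primes represented by a primitive positive definite binary quadratic form $F$ of discriminant $-3D$. Let $\pi_F(x)$ be the number of them up to $x$.

A prime is represented only by primitive vectors, and the ellipse $F\le x$ has area $2\pi x/\sqrt{3D}$. If the lattice points in this ellipse lie on a line, then at most two of them are primitive. Otherwise their number is at most a constant times the area. Thus $\pi_F(x)\ll1+x/\sqrt D$. Summing over dyadic intervals, we see that the primes with $Y\le\ell\le(3D)^3$ contribute
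\[
\ll\frac1Y+\frac{\log D}{\sqrt D}.
\]

For larger primes we use Zaman's Brun--Titchmarsh inequality \cite[Corollary~1.2]{Zaman}. For a primitive positive definite form of discriminant $-\Delta$, it gives $\pi_F(x)\ll x/(h(-\Delta)\log x)$ for $x\ge\Delta^3$, with an absolute constant. By partial summation, the primes with $(3D)^3<\ell\le Z$ contribute $\ll(\log\log Z)/h_D^*$. Now apply \eqref{eq:siegel}.
\end{proof}

\section{The main theorem}\label{sec:main}

\subsection{Statement}
We first show that a single witness is enough.

\begin{theorem}\label{thm:divergence}
Let $a\in\{13,17\}$, and suppose that there is a witness of type $a$. Then
\[
\sum_{D\in\DD_a}D^{-1/3}=\infty.
\]
\end{theorem}

Witnesses of both types are given in \S\ref{ss:examples}.

\subsection{Proof of Theorem~\ref{thm:divergence}}
Suppose that the series converges. For an admissible integer $P$ of type $a$, put
\[
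\Psi(P)=\sum_{D\in\DD_a}\Bigl(\frac{r_D(P)}{h_D^*}\Bigr)^{3/4}.
\]
This is finite, since $r_D(P)\le2^{\omega(P)}$ and $(h_D^*)^{-3/4}\ll D^{-1/3}$ by \eqref{eq:siegel}.

\emph{Choosing a witness with $\Psi$ small.} Let $P$ be a witness of type $a$, and let $\ell\in\PP_P$. By \eqref{eq:r}, the number $r_D(P\ell)$ equals $2r_D(P)$ if $\ell$ splits in $\QQ(\sqrt{-3D})$, and it is zero otherwise. If $r_D(P)\ne0$, then Lemma~\ref{lem:density}(a) applies. Thus, for every $D\in\DD_a$, the average of $r_D(P\ell)^{3/4}$ over the primes $\ell\le Z$ in $\PP_P$ tends to $2^{-1/4}r_D(P)^{3/4}$ as $Z\to\infty$.

Each term of $\Psi(P\ell)$ is at most $2^{3/4}$ times the corresponding term of $\Psi(P)$. By dominated convergence, the average of $\Psi(P\ell)$ tends to $2^{-1/4}\Psi(P)$. Since $2^{-1/4}<9/10$, there is an $\ell\in\PP_P$ with
\[
\Psi(P\ell)\le\tfrac9{10}\Psi(P).
\]
By Proposition~\ref{prop:production}, $P\ell$ is again a witness of type $a$. Repeating this step, we obtain a witness $P$ of type $a$ such that
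\begin{equation}\label{eq:small}
\Psi(P)<\tfrac1{36}.
\end{equation}
Fix this $P$, and put $\delta=1/[L_P:\QQ]$. Then
\begin{equation}\label{eq:total}
\sum_{\ell\in\PP_P,\ \ell\le Z}\frac1\ell=(\delta+o(1))\log\log Z
\qquad(Z\to\infty).
\end{equation}

\emph{Counting the auxiliary primes.} For every $\ell\in\PP_P$, Propositions~\ref{prop:production} and~\ref{prop:field} give a discriminant $D(\ell)\in\DD_a$ that belongs to $P\ell$. We divide the primes according to the size of $D(\ell)$.

Let $B\ge1$ and $Z\ge16$. Apply Lemma~\ref{lem:classes}, and then Lemma~\ref{lem:uniform} with $Y=D^{1/3}/(2P)$. This gives
\[
\sum_{\substack{\ell\in\PP_P,\ \ell\le Z\\ D(\ell)>B}}\frac1\ell
\ll_P\log\log Z\sum_{D\in\DD_a,\ D>B}D^{-1/3}.
\]
The implied constant is independent of $B$ and $Z$. Since the series converges, we can fix $B$ so that the left-hand side is at most $(\delta/4)\log\log Z$ for every $Z\ge16$.

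The primes with $D(\ell)\le B$ lie in the finite union of the sets $S(D,C)$ with $D\in\DD_a$, $D\le B$ and $C\in\mathcal C_D(P)$. Only those $D$ with $r_D(P)\ne0$ occur, and for them $\gcd(D,6P)=1$. By Lemmas~\ref{lem:classes} and~\ref{lem:density}(b), the relative density of this union in $\PP_P$ is at most
\[
\sum_{D\in\DD_a}\frac{18\,r_D(P)}{h_D^*}\le18\,\Psi(P)<\frac12.
\]
The first inequality holds because every quotient $r_D(P)/h_D^*$ is less than $1$, by \eqref{eq:small}.

Together, the two estimates bound the left-hand side of \eqref{eq:total} by $(3\delta/4+o(1))\log\log Z$. This contradiction proves the theorem. \qed

\subsection{Two witnesses}\label{ss:examples}

\begin{lemma}\label{lem:examples}
The integers $4$ and $5$ are witnesses, of types $13$ and $17$ respectively.
\end{lemma}

\begin{proof}
In both cases only $Q=\pm1$ contributes to \eqref{eq:w}, so
\[
w(4)=2c(229),\qquad w(5)=2c(473).
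\]
Both $229$ and $473=11\cdot43$ are fundamental discriminants. By Lemma~\ref{lem:valuation}, it is enough to prove that $h(D)=3$ and $v(\log_3\varepsilon_D)=1$ for each of them. Lemma~\ref{lem:cubic} gives $3\mid h(D)$. In view of \eqref{eq:log}, it remains to show that $h(D)\mid3$ and to find a unit $\eta$ with $v(\log_3\eta)=1$.

Let $D=229$. The Minkowski bound is less than $8$. The primes $2$ and $7$ are inert, while $3$ and $5$ split. The integers $(13+\sqrt{229})/2$ and $(11+\sqrt{229})/2$ have norms $-15$ and $-27$, and the second is not divisible by $3$. Hence the class group is generated by a prime above $3$ whose cube is principal. The unit $\eta=(15+\sqrt{229})/2$ satisfies $\eta^2-1=15\eta$, so $v(\log_3\eta)=1$.

Let $D=473$. The Minkowski bound is less than $11$. The primes $3$ and $5$ are inert, while $2$ and $7$ split. The integers $(23+\sqrt{473})/2$ and $(21+\sqrt{473})/2$ have norms $14$ and $-8$, and the second is not divisible by $2$. Hence the class group is generated by a prime above $2$ whose cube is principal. The unit $\eta=87+4\sqrt{473}$ satisfies
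\[
-\eta^2=-15137-696\sqrt{473}\equiv1-3\sqrt{473}\pmod9,
\]
so $v(\log_3\eta)=1$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Every $D\in\DD_a$ satisfies $D\equiv a\pmod{24}$ and $v(h(D))=1$. The divergence therefore follows from Theorem~\ref{thm:divergence} and Lemma~\ref{lem:examples}. If the counting function were at most $X^{1/3}/(\log X)^{1+\epsilon}$ for all large $X$, then the discriminants in $(2^j,2^{j+1}]$ would contribute $O(j^{-1-\epsilon})$ to the series, and the series would converge.
\end{proof}

\section{Application to Iwasawa invariants}\label{sec:iwasawa}

For $D\in\DD_{13}$ we know the class group at $3$, the valuation of the $3$-adic regulator, and the Frobenius elements of the primes above $3$. These data determine the Iwasawa module. The argument is a special case of the one behind Greenberg's criterion for split primes \cite[Theorem~2]{Greenberg}.

\begin{proposition}\label{prop:iwasawa}
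Let $D\in\DD_{13}$ and $K=\QQ(\sqrt D)$. Then $A(K_n)\cong\ZZ/3\ZZ$ for every $n\ge0$.
\end{proposition}

\begin{proof}
Put $K_\infty=\bigcup_nK_n$, and let $\gamma$ be a topological generator of $\Gal(K_\infty/K)$. The prime $3$ splits in $K$, and both primes above it are totally ramified in $K_\infty$. Since $|A(K)|=3$, the field $H$ of Lemma~\ref{lem:cubic} is the Hilbert $3$-class field of $K$. We have $H\cap K_\infty=K$.

Let $\Omega$ be the maximal abelian pro-$3$ extension of $K$ unramified outside $3$. By class field theory, $\Gal(\Omega/H)$ is the quotient of $(1+3\ZZ_3)^2$ by the closed subgroup generated by $(\varepsilon_D^2,\varepsilon_D^{-2})$. Since $v(\log_3\varepsilon_D)=1$, the element $\varepsilon_D^2$ topologically generates $1+3\ZZ_3$. The quotient is therefore isomorphic to $\ZZ_3$. As $\Omega$ contains the $\ZZ_3$-extension $HK_\infty$ of $H$, we obtain $\Omega=HK_\infty$.

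Let $\mathcal X$ be the Galois group of the maximal unramified abelian pro-$3$ extension of $K_\infty$. The fixed field of $(\gamma-1)\mathcal X$ is the largest subextension that is abelian over $K$. It contains $HK_\infty$ and is contained in $\Omega$. Hence
\[
\mathcal X/(\gamma-1)\mathcal X\cong\Gal(HK_\infty/K_\infty)
\cong\Gal(H/K)\cong\ZZ/3\ZZ.
\]

Let $\pf$ be a prime of $K$ above $3$, and let $\varphi\in\mathcal X$ be the Frobenius element of the unique prime of $K_\infty$ above $\pf$. This prime is fixed by $\gamma$, so $(\gamma-1)\varphi=0$. The image of $\varphi$ in $\Gal(H/K)$ is the Frobenius element of $\pf$, which is nontrivial by Lemma~\ref{lem:cubic}. By Nakayama's lemma, $\varphi$ generates $\mathcal X$ over $\ZZ_3[[\gamma-1]]$. Thus $(\gamma-1)\mathcal X=0$ and $\mathcal X\cong\ZZ/3\ZZ$.

Since $K_\infty/K$ is totally ramified at $\pf$, the natural maps $\mathcal X\to A(K_n)\to A(K)$ are surjective. The first and last groups have order $3$, and the proposition follows.
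\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iwasawa}]
Combine Proposition~\ref{prop:iwasawa} with Theorem~\ref{thm:divergence} and Lemma~\ref{lem:examples} for $a=13$.
\end{proof}

\end{document}
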